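\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\setlist[enumerate,1]{label=\roman*\textup{)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{nota}[equation]{Notation}
\newtheorem{syno}[equation]{Synopsis}

\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
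\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sG}{\mathsf G}
\newcommand{\sW}{\mathsf W}
\newcommand{\sN}{\mathsf N}
\newcommand{\sC}{\mathsf C}
\newcommand{\rH}{\mathrm H}
\newcommand{\hG}{\widehat G}

\begin{document}

\title{Motivic Langlands parameters over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift Langlands parameters of a global function field, for arbitrary reductive groups, to tensor functors with values in Andr\'e's category of motives, after enlarging the target by a torus. We also prove a form of Drinfeld's lemma for these motives.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and goals}
A Langlands parameter for a split reductive group $G$ is a homomorphism from a Galois group to the dual group $\hG$.
Equivalently, it is a tensor functor from representations of $\hG$ to Galois representations.
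Reciprocity predicts that this functor factors through motives.

Over a global function field, Drinfeld and L.~Lafforgue \cite{Laf02} found the parameters for $\GL_n$ in the cohomology of moduli of shtukas.
V.~Lafforgue \cite{Laf18} attached parameters to cusp forms on any reductive group.
He conjectured \cite[Conj.~12.12]{Laf18} that his decomposition of the space of cusp forms is indexed by motivic parameters and does not depend on $\ell$.
The motivic Satake equivalence of Richarz and Scholbach \cite{RS21} belongs to a program aimed at this conjecture, whose later steps include a motivic Drinfeld lemma.

The goal of this paper is to construct motivic parameters without assuming the standard conjectures or the Tate conjecture.
It is not enough to find each Galois representation in the cohomology of some variety.
The invariant tensors of $\hG$, for instance the Lie bracket when $\hG=E_8$, must also be morphisms of motives.
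We obtain them in Andr\'e's category \cite{And96}, whose morphisms are generated by algebraic cycles and inverses of Lefschetz operators.

\subsection{Results}
Let $F$ be the function field of a smooth, projective, geometrically connected curve $X$ over a finite field $k$.
Fix a prime $\ell$ invertible in $k$ and put $\Lambda=\overline{\mathbf Q}_\ell$.
We write $\Gamma_F$ for the absolute Galois group and $\Delta\subset\Gamma_F$ for the geometric one.
Let $\Mot(F)$ be the category of Andr\'e motives with coefficients in $\Lambda$, and let $\rho_\ell$ be its realization functor.
A motive is \emph{constant} if it comes from $k$.

The Frobenius at a closed point of $X$ is an endomorphism of one fibre of a motive.
Its average over the geometric monodromy turns out to be motivated on the generic fibre, where it plays the role of a Hecke operator.
With the Chebotarev density theorem this gives the following.
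\medskip

\noindent{\bf Theorem A.} {\it Let $M\in\Mot(F)$. The projectors onto the $\Delta$-isotypic components of $\rho_\ell(M)$ are motivated over $\overline F$. The $\Delta$-invariants form a constant direct summand of $M$.} (\ref{fixed}, \ref{hecke})
\medskip

Let $F_n$ be the function field of $X^n$.
Drinfeld's lemma turns lisse sheaves with partial Frobenius structures into representations of $\Gamma_F^n$.
The motives then split as well.
\medskip

\noindent{\bf Theorem B.} {\it If the realization of $M\in\Mot(F_n)$ comes from a representation of $\Gamma_F^n$, then $M$ is a direct summand of $M_1\boxtimes\dots\boxtimes M_n$ for some $M_i\in\Mot(F)$.} (\ref{drinfeld})
\medskip

The \emph{monodromy group} of a Galois representation is the Zariski closure of its image.
Let $\Rep^{\mathrm{ad}}(\Gamma_F)$ be the Tannakian category of representations whose monodromy group has semisimple adjoint identity component.
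We deduce from Theorem A that the motivic Galois group of $\overline F$ acts on connected geometric monodromy groups by inner automorphisms.
This has the following consequence.
\medskip

\noindent{\bf Theorem C.} {\it There is a tensor functor $\Rep^{\mathrm{ad}}(\Gamma_F)\to\Mot(F)$ whose composition with $\rho_\ell$ is the inclusion. Every Galois equivariant map between motives in its image is motivated.} (\ref{adjoint})
\medskip

A \emph{parameter} is a continuous, semisimple, almost everywhere unramified homomorphism $\sigma\colon\Gamma_F\to\hG(\Lambda)$ whose Frobenius eigenvalues are Weil numbers.
The last condition is automatic if its monodromy group $H$ has semisimple identity component $H^\circ$.
We call $\sigma$ \emph{motivic} if $V\mapsto V\circ\sigma$ is the realization of a tensor functor $\Rep(\hG)\to\Mot(F)$.

Centers make it necessary to enlarge the dual group.
Let $\widehat T\subset\hG$ be a maximal torus and put
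\[
\hG_+=\hG\times^{Z(\hG)}\widehat T .
\]
The modified dual group $\hG\times^{\mu_2}\Gm$ of \cite{RS21} maps to $\hG_+$ through the cocharacter $2\rho$.
\medskip

\noindent{\bf Theorem D.} {\it Let $\sigma\colon\Gamma_F\to\hG(\Lambda)$ be a parameter with monodromy group $H$.
\begin{enumerate}
\item If $Z(H^\circ)$ lies in a torus of $\hG$ centralizing $H$, then $\sigma$ is motivic. In particular, if $Z(H^\circ)\subset Z(\hG)$, then $\sigma$ is motivic as a parameter with values in $\hG_+$. \textup{(\ref{central})}
\item In general, $\sigma$ is motivic as a parameter with values in a group $H\cdot T\supset H$, where $T$ is a normal torus commuting with $H^\circ$. \textup{(\ref{general})}
\item Suppose that, over finite extensions of $k$, every rank one motive with trivial realization is trivial. Then every parameter is motivic. \textup{(\ref{rankone})}
\end{enumerate}}
\medskip

There is no hypothesis on the ramification, the genus or the characteristic.
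For example, every Zariski dense parameter for a simply connected semisimple group $G$ is motivic, with motivic Galois group exactly $\hG$, see \S\ref{cusp}.

These results fall short of V.~Lafforgue's conjecture in three ways.
The correspondences are motivated, and we do not show that they are algebraic.
The coefficients are $\ell$-adic, and we prove nothing about independence of $\ell$.
Outside case i), we can remove the torus only under the hypothesis in iii), which is a special case of the Tate conjecture.

\subsection{Related and future work}
Drinfeld \cite[\S6.6]{Dri18} defines motivic parameters unconditionally by means of an $\ell$-independent completion of the Galois group.
His definition does not produce motives.
Gaitsgory, Lin and Reeves \cite{GLRe} use it to put a rational structure on the excursion algebra.
Over local fields, Scholze \cite{Sch25} proves independence of $\ell$ of the parameters by motivic methods.
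For rigid local systems, motives with exceptional monodromy were constructed by Yun \cite{Yun14}, and F{\ae}rgeman \cite{Fae24} proves geometric origin for general groups on complex curves.

Several ideas used below are borrowed.
Proposition \ref{fixed} is a variant of Andr\'e's deformation principle \cite[Thm.~0.5]{And96}, see also \cite{And06}.
Its proof uses the perverse filtration as in the work of de Cataldo and Migliorini \cite{dCM15}.
The motivic Galois group is the one of Andr\'e and Kahn \cite{AK02}.
Enlarging a finite center to a torus in order to lift representations goes back to Tate, and was studied for motives by Patrikis \cite{Pat19}.
A simple Frobenius eigenvalue is used to split a Brauer class, as in Chin \cite{Chi03}.

It would be interesting to prove the hypothesis of Theorem D iii).
It would also be interesting to represent our correspondences by cycles on moduli of shtukas, as envisaged in \cite{RS21}.

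\section{Motives over function fields}
In this section, we collect the results from the literature that we need.
We treat motives in \S\ref{mot} and Galois representations in \S\ref{gal}.

\begin{nota}
We keep $k$, $X$, $F$, $\Delta$ and $\Lambda$ as in the introduction. The field $k$ has characteristic $p$ and $q$ elements.
The letter $K$ denotes a finitely generated extension of $k$, and $\Gamma_K=\operatorname{Aut}(\overline K/K)$.
Cohomology is taken over an algebraic closure, with coefficients in $\Lambda$.
Algebraic groups are over $\Lambda$.
\end{nota}

\subsection{Motivated classes}\label{mot}
Let $Y$ be smooth and projective over $\overline K$.
A class on $Y$ is \emph{motivated} if it is a $\Lambda$-linear combination of classes $\mathrm{pr}_{Y*}(\alpha\cup *\beta)$.
Here $\alpha,\beta$ are algebraic classes on some $Y\times Y'$, and $*$ is the Lefschetz involution of a product polarization, which exists by \cite[4.1.1]{Del80}.

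\begin{syno}\label{synopsis}
For i) and ii) we refer to \cite[\S\S2, 4]{And96}.
\begin{enumerate}
\item Motivated correspondences are stable under composition, transposition and external products. They include the algebraic ones, the K\"unneth projectors, the inverses of the hard Lefschetz isomorphisms and the components of the Lefschetz decomposition. If $Y$ is defined over $K$, then $\Gamma_K$ acts on its motivated classes through a finite quotient.
\item Let $\Mot(K)$ be the pseudo-abelian category built from smooth projective schemes over the perfect closure of $K$, their Tate twists, and $\Gamma_K$-invariant motivated correspondences. After the usual change of signs it is a rigid tensor category, and $\rho_\ell$ is a faithful tensor functor to representations of $\Gamma_K$. It is not known to be abelian.
\item For $K'/K$ finite separable, regarding a $K'$-scheme as a $K$-scheme gives a functor $\Ind$. It is adjoint to base change on both sides and realizes to induction.
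\item Let $C$ be a smooth, geometrically connected curve over $K$. Finitely many objects and morphisms of $\Mot(K(C))$ involve only finitely many varieties, ample bundles and cycles. They therefore specialize at almost all closed points of $C$, compatibly with realizations. In particular, the constant motives form a full subcategory equivalent to $\Mot(K)$.
\end{enumerate}
\end{syno}

\subsection{Galois representations}\label{gal}
Representations of $\Gamma_F$ are finite-dimensional, continuous, defined over a finite extension of $\mathbf Q_\ell$, and unramified almost everywhere.
The same conventions apply to each factor of $\Gamma_F^n$.
A \emph{$q$-Weil number} is an algebraic number which is a unit away from $p$ and has absolute value $q^{w/2}$ under every complex embedding, for one $w\in\mathbf Z$.
A representation is \emph{Weil} if, for almost all closed points $x$, the eigenvalues of the geometric Frobenius $\Fr_x$ are $q^{\deg x}$-Weil numbers.
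Realizations of motives are Weil by Deligne's theorem.

\begin{theo}[L.~Lafforgue]\label{lafforgue}
Let $V$ be an irreducible representation of $\Gamma_F$.
\begin{enumerate}
\item If $\det V$ has finite order, then $V$ is Weil.
\item Every irreducible constituent of $V|_\Delta$ occurs in $\rho_\ell(M)$ for some $M\in\Mot(F)$.
\end{enumerate}
\end{theo}

\begin{proof}
Part i) is contained in \cite[Thm.~VII.6]{Laf02}.
For ii), a constant twist makes $\det V$ of finite order.
By \cite[Thm.~VI.9]{Laf02} and its proof, a Tate twist of $V\boxtimes V^\vee$ is a subquotient of the compactly supported cohomology of a truncated stack of shtukas over the generic point of $X^2$.
Fix the second leg at a general closed point and pass to the coarse space.
Then our constituent occurs in $\rH^*_c(Z)$ for a variety $Z$ over $F$.
By de Jong's theorem \cite{dJ96}, a dense open subset of $Z$ has a finite cover which is open in a smooth projective variety over the perfect closure of $F$.
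Induction on $\dim Z$ concludes.
\end{proof}

\begin{lemm}\label{honda}
Every Weil character of $\Gamma_F$ is the realization of a motive.
\end{lemm}

\begin{proof}
By class field theory, the character is the product of one of finite order, which is an Artin motive, and of $\alpha^{\deg}$ for a $q$-Weil number $\alpha$ of some weight $w$.
Choose $\beta$ with $\beta^m=\alpha q^{-w/2}$.
For large $m$, both $q^{1/2}$ and $\pi=q^{1/2}\beta$ are integral Weil numbers of weight one.
By Honda's theorem they are Frobenius eigenvalues on $\rH^1$ of abelian varieties over $k$.
By Tate's theorem, corresponding eigenlines are cut out by endomorphisms with coefficients in $\Lambda$, see \cite{Tat71} for both results.
Now use $\alpha=\pi^m(q^{1/2})^{w-m}$.
\end{proof}

\section{Monodromy projectors}
In this section, we prove Theorems A and B.

\subsection{The fixed part}
Let $C$ be a smooth, geometrically connected curve over $K$, and let $\Delta_C$ be the kernel of $\Gamma_{K(C)}\to\Gamma_K$.
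For $M\in\Mot(K(C))$, the action of $\Delta_C$ on $\rho_\ell(M)$ is semisimple \cite[3.4.13]{Del80}.
Let $P$ be the equivariant projector onto the invariants.

\begin{prop}\label{fixed}
The projector $P$ is an endomorphism of $M$, and its image is a constant motive.
\end{prop}

\begin{proof}
We will prove the following assertion.
\begin{itemize}
\item[($*$)] There are a motive $B$ over a finite extension of $K$ and $\Delta_C$-equivariant maps $a\colon\rho_\ell(B)\to\rho_\ell(M)$ and $b\colon\rho_\ell(M)\to\rho_\ell(B)$, motivated over $\overline{K(C)}$, such that $ab=P$.
\end{itemize}
This suffices.
Indeed, $P$ is then motivated, and it is Galois invariant because $\Delta_C$ is normal.
The maps $a$ and $b$ are morphisms over $K'(C)$ for a finite separable extension $K'/K$.
Hence $PM$ is a summand of the constant motive $\Ind B$, and it is constant by Synopsis \ref{synopsis} iv).
\smallskip

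\noindent{\it Reductions.}
Assertion ($*$) passes to sums, summands and Tate twists.
It may also be checked after a finite extension of $K(C)$.
To see this, suppose that $a'$ and $b'$ work for an open subgroup of $\Delta_C$, with projector $P'$.
The averages of their $\Delta_C$-conjugates are $Pa'$ and $b'P$.
These are motivated, and their composite is $PP'P=P$.

By the alteration theorem over a curve \cite[Exp.~X, Thm.~2.4]{ILO14}, we may thus assume that $M$ is the motive of the smooth generic fibre $Y$ of a map $f\colon\cY\to\overline C$.
Here $\overline C$ is a smooth projective curve over $\overline K$, and $\cY$ is smooth and projective over $\overline K$, of dimension $d+1$.
Let $\eta$ be an ample class on $\cY$.
Let $i^*$ and $i_*$ be the restriction and Gysin maps for $Y\to\cY$.
They are algebraic and $\Delta_C$-equivariant, and $i^*i_*=0$.
We omit Tate twists.
\smallskip

\noindent{\it The perverse filtration.}
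Put $\cP^m={}^{\mathrm p}\rH^m(Rf_*\Lambda[d+1])$.
The complex $Rf_*\Lambda[d+1]$ is the sum of the $\cP^m[-m]$, each $\cP^m$ is semisimple, and $\eta^m\colon\cP^{-m}\to\cP^m$ is an isomorphism for $m\ge0$.
This is \cite[5.3.8, 5.4.5, 5.4.10]{BBD82}, extended to $\overline K$ by spreading out as in \S6 there.
So $\rH^{d+1+m}(\cY)$ has a three-step filtration whose graded pieces, from sub to quotient, are
\[
\rH^1(\overline C,\cP^{m-1}),\qquad \rH^0(\overline C,\cP^m),\qquad \rH^{-1}(\overline C,\cP^{m+1})=\rH^{d+1+m}(Y)^{\Delta_C}.
\]
The map onto the last piece is $i^*$.
The filtration is self-dual, so its first step is the annihilator of $\ker i^*$, which is $\operatorname{im}i_*$.
Thus $i^*$ maps onto the invariants, and for $j\ge0$ we have an isomorphism
\begin{equation}\label{relHL}
\eta^{j+1}\colon(\ker i^*/\operatorname{im}i_*)^{d-j}\xrightarrow{\ \sim\ }(\ker i^*/\operatorname{im}i_*)^{d+j+2}.
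\end{equation}

\noindent{\it Primitive classes.}
Let $I_j\subset\rH^{d-j}(Y)$ be the space of primitive invariant classes.
Consider the motivated endomorphism
\[
u_j\colon\rH^{d-j}(Y)\xrightarrow{\eta^j}\rH^{d+j}(Y)\xrightarrow{i_*}\rH^{d+j+2}(\cY)\xrightarrow{(\eta^{j+1})^{-1}}\rH^{d-j}(\cY)\xrightarrow{i^*}\rH^{d-j}(Y).
\]
Its image lies in $I_j$, since $\eta^{j+1}u_j=i^*i_*\eta^j=0$.
Conversely, write $y\in I_j$ as $i^*w$.
Then $\eta^{j+1}w\in\ker i^*$.
By \eqref{relHL}, we may change $w$ by an element of $\ker i^*$ so that $\eta^{j+1}w\in\operatorname{im}i_*$.
Hence the image of $u_j$ is exactly $I_j$.

The operator $u_j$ is self-adjoint for the nondegenerate form $\langle y,\eta^jy'\rangle$, so its kernel is $I_j^\perp$.
This form is $\Delta_C$-invariant and nondegenerate on primitive classes.
By semisimplicity it is nondegenerate on $I_j$.
Therefore $\rH^{d-j}(Y)=I_j\oplus\ker u_j$, and the orthogonal projector $p_j$ onto $I_j$ is a polynomial in $u_j$ without constant term.
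In particular, $p_j$ factors through $\rH^{d-j}(\cY)$ by equivariant motivated maps.

On primitive classes $p_j$ agrees with $P$.
If $y=\sum\eta^e\lambda_{j,e}(y)$ is the Lefschetz decomposition, with $\lambda_{j,e}(y)$ primitive of degree $d-j$, then $P=\sum\eta^ep_j\lambda_{j,e}$.
This proves ($*$), with $B$ a sum of twists of the motive of $\cY$.
\end{proof}

\subsection{Averages of Frobenius elements}
We return to the field $F$.
For $M\in\Mot(F)$, the projector $P$ of $M^\vee\otimes M$ maps $\End(\rho_\ell M)$ onto the commutant of $\Delta$.

\begin{prop}\label{hecke}
For every $\gamma\in\Gamma_F$, the endomorphism $P(\gamma)$ of $\rho_\ell(M)$ is motivated over $\overline F$.
So are the projectors onto the $\Delta$-isotypic components of $\rho_\ell(M)$.
\end{prop}

\begin{proof}
By Proposition \ref{fixed}, we have $P=ab$ with morphisms $b\colon M^\vee\otimes M\to B_F$ and $a\colon B_F\to M^\vee\otimes M$, where $B\in\Mot(k)$.
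Let $x$ be a closed point at which $M$ and $b$ specialize, and choose any place of $\overline F$ above it.
The Frobenius endomorphism of $M_x$ is an algebraic class in $(M^\vee\otimes M)_x$, with realization $\Fr_x$.
Hence $b(\Fr_x)$ is a motivated class of $B$ over $\overline k$.
Pulling it back to $\overline F$ and applying $a$ shows that $P(\Fr_x)$ is motivated.

By Chebotarev, these elements $\Fr_x$ span the same subspace of $\End(\rho_\ell M)$ as $\Gamma_F$.
So $P(u)$ is motivated for every $u$ in this subspace.
An isotypic projector $e$ lies in the span of $\Delta$ and satisfies $P(e)=e$.
\end{proof}

\subsection{Drinfeld's lemma}

\begin{theo}\label{drinfeld}
If the realization of $M\in\Mot(F_n)$ comes from a representation of $\Gamma_F^n$, then $M$ is a direct summand of an external product of motives over $F$.
\end{theo}

\begin{proof}
Let $\Delta_n$ be the geometric Galois group of $F_n$.
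It acts semisimply on realizations \cite[3.4.13]{Del80}.
Apply Proposition \ref{fixed} along the tower $F_n\supset\dots\supset F_1\supset k$.
We find that on any motive over $F_n$, the projector $P$ onto the $\Delta_n$-invariants is a morphism whose image comes from $k$.

The map $\Delta_n\to\Delta^n$ is surjective, so the irreducible $\Delta_n$-constituents of $\rho_\ell(M)$ are external products.
By Theorem \ref{lafforgue} ii), there is a motive $E=M_1\boxtimes\dots\boxtimes M_n$ in whose realization each such constituent $\tau$ has multiplicity $m_\tau>0$.
Consider
\[
M\xrightarrow{\ \mathrm{coev}\ }E\otimes E^\vee\otimes M\xrightarrow{\ 1\otimes P\ }E\otimes E^\vee\otimes M\xrightarrow{\ \mathrm{ev}\ }M .
\]
This is the partial trace of $P$, so it acts on the $\tau$-isotypic component by $m_\tau/\dim\tau$.
It is therefore invertible, with inverse a polynomial in it.
It factors through $E\otimes P(E^\vee\otimes M)$.
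The second factor comes from $k$ and can be absorbed into $M_1$.
\end{proof}

\section{The motivic Galois group}
In this section, we locate the geometric monodromy inside the motivic Galois group.
The result is Theorem \ref{structure}.

\subsection{Tannakian structure}
A morphism $u\colon M\to M'$ is \emph{negligible} if $\tr(vu)=0$ for all $v\colon M'\to M$.
Every object of $\Mot(F)$ is killed by an exterior power.
By \cite[Thms.~9.2.2, 16.1.1]{AK02}, the quotient by the negligible morphisms is therefore semisimple Tannakian, and the quotient functor $Q$ is conservative and has a tensor section $s$.

Fix $s$, and let $\cG$ be the group of tensor automorphisms of $\rho_\ell\circ s$.
It is pro-reductive, and we obtain
\[
\Rep(\cG)\xrightarrow{\ s\ }\Mot(F)\xrightarrow{\ Q\ }\Rep(\cG),\qquad r\colon\Gamma_F\to\cG(\Lambda).
\]
For each motive $M$, we choose an isomorphism $M\simeq sQM$ lifting the identity.
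Then $\cG$ acts on $\rho_\ell(M)$, extending the Galois action, and
\begin{equation}\label{split}
\Hom(M,M')=\Hom_\cG(\rho_\ell M,\rho_\ell M')\oplus\{\text{negligible morphisms}\}.
\end{equation}
There are no nonzero negligible morphisms between Artin motives.
They therefore define a map $\cG\to\Gamma_F$ of which $r$ is a section.
Let $\cG^1$ be its kernel.
For a finite Galois extension $F'/F$, let $\cG_{F'}$ be the preimage of $\Gamma_{F'}$.

\begin{lemm}\label{idempotent}
The algebra $\End(M_{F'})$ is the direct sum of $\End_{\cG_{F'}}(\rho_\ell M)$ and a nilpotent ideal.
Its central idempotents commute with $\cG_{F'}$.
\end{lemm}

\begin{proof}
Let $R$ be the Artin motive of $\Spec F'$.
The two adjunctions identify $\End(M_{F'})$ with $\Hom(M,M\otimes R)$ and with $\Hom(M\otimes R,M)$.
They respect the trace pairings up to the factor $[F':F]$.
By \eqref{split} and Frobenius reciprocity, $\End(M_{F'})$ is the direct sum of $\End_{\cG_{F'}}(\rho_\ell M)$ and the kernel of the trace form.
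This kernel is a nilpotent ideal.

The component $e'$ of a central idempotent $e$ in the first summand is an idempotent.
It commutes with $e$, and $e-e'$ is nilpotent, so $e=e'$.
\end{proof}

\subsection{The action on monodromy}
\begin{nota}\label{quotient}
Let $\sG$ be an algebraic quotient of $\cG$.
We denote by $\sG^1$ the image of $\cG^1$, and by $\sW$ and $\sN$ the Zariski closures of the images of $\Gamma_F$ and $\Delta$.
The group $\sN$ is reductive, and $\sW/\sN$ is commutative.
Let $\sC$ be the centralizer of $\sN^\circ$ in $\sG^1$.
\end{nota}

\begin{theo}\label{structure}
The subgroup $\sC$ is normal in $\sG$, and
\[
\sG^1=\sN^\circ\cdot\sC,\qquad \sG=\sW\cdot\sC .
\]
After enlarging the quotient $\sG$, we also have $\sW\cap\sG^1=\sW^\circ$.
\end{theo}

\begin{proof}
Let $V$ be a representation of $\sG$.
Choose $F'$ so that the image of $\Gamma_{F'}$ lies in $\sW^\circ$ and the image of its geometric subgroup is dense in $\sN^\circ$.
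The projectors onto the $\sN^\circ$-isotypic components of $V$ are $\Gamma_{F'}$-invariant.
By Proposition \ref{hecke} over $F'$, they are endomorphisms of $(sV)_{F'}$.
They are central, because they lie in the span of $\Gamma_{F'}$.
By Lemma \ref{idempotent}, the group $\sG^1$ preserves every $\sN^\circ$-isotypic component of every $V$.

A reductive subgroup is the pointwise stabilizer of its invariants in all representations \cite[Ch.~I, Prop.~3.1]{DMOS82}.
Hence $\sG^1$ normalizes $\sN^\circ$.
Every irreducible representation of $\sN^\circ$ occurs in some $V$, so $\sG^1$ fixes its isomorphism class.
Thus $\sG^1$ acts trivially on the based root datum of $\sN^\circ$, which means that it acts by inner automorphisms.

Since $\sG/\sG^1$ is finite, $\sG^1$ contains $\sN^\circ$ and $\sW^\circ$.
This gives $\sG^1=\sN^\circ\sC$.
Since $r$ is a section, $\sG=\sW\sG^1=\sW\sC$.
The groups $\sN^\circ$ and $\sG^1$ are normal in $\sG$, hence so is $\sC$.
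For the last assertion, replace $\sG$ by the image of $\cG$ in $\sG\times\pi_0(\sW)$, where the second map factors through $\cG\to\Gamma_F$.
This does not change $\sW$.
\end{proof}

\section{The dual group}
In this final section, we construct the motivic parameters.
We start with one class of representations in \S\ref{linear} and treat arbitrary groups in \S\ref{parameters}.
In \S\ref{cusp} we return to cusp forms.

\subsection{Strongly irreducible representations}\label{linear}
A representation of $\Gamma_F$ is \emph{strongly irreducible} if it is irreducible on every open subgroup.
If $H$ is its monodromy group, then the derived group of $H^\circ$ acts irreducibly.
It is contained in the connected geometric monodromy group, which therefore acts irreducibly as well.

\begin{lemm}\label{simple}
Let $V$ be strongly irreducible.
Outside any finite subset of $X$, there are two closed points $x$ of coprime degrees such that $\Fr_x$ has a simple eigenvalue on $V$.
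\end{lemm}

\begin{proof}
Each component of $H$ contains an element $h$ normalizing a Borel pair of $H^\circ$.
It commutes with the sum $\mu$ of the positive coroots.
The top weight space of $\mu$ in $V$ is a line, so $h\mu(z)$ has a simple eigenvalue for general $z$.
Having a simple eigenvalue is a Zariski open condition.
It thus defines an open subset of $\Gamma_F$ which meets every coset of every open subgroup.
By Chebotarev, for each $m$ this subset contains $\Fr_x$ for infinitely many $x$ with $\deg x\equiv1\bmod m$.
\end{proof}

\begin{prop}\label{irreducible}
Every strongly irreducible Weil representation $V$ is the realization of a motive.
\end{prop}

\begin{proof}
By Theorem \ref{lafforgue} and Proposition \ref{hecke}, there is a nonzero $M\in\Mot(F)$ whose realization is $\Delta$-isotypic of type $V$.
Then $\rho_\ell(M)=V\otimes A$ for a representation $A$ of $\Gamma_k$.
Let $\varphi$ be the Frobenius on $A$.
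Since $\Delta$ spans $\End(V)$, some $\gamma\in\Gamma_F$ above the Frobenius of $k$ has nonzero trace on $V$.
Then $P(\gamma)$ is a nonzero multiple of $1\otimes\varphi$.
So $1\otimes\varphi\in\End(M)$, and we may assume that $\varphi$ has a single eigenvalue.
It remains to divide $M$ by $A$.

The object $\cE=P(M^\vee\otimes M)$ is an algebra acting on $M$, with realization $\End(A)$.
By Proposition \ref{fixed} and Synopsis \ref{synopsis} iv), it comes from an algebra $\cE_0$ in $\Mot(k)$.
Choose $x_1,x_2$ as in Lemma \ref{simple}, such that $M$ and its $\cE$-action specialize at both points.
Then $\cE_0$ acts on $M_{x_i}$.
A polynomial in the Frobenius of $M_{x_i}$ realizes to a rank one projector of $V$ tensored with $1_A$.
It cuts out an $\cE_0$-module of rank $\dim A$ over the residue field of $x_i$.
Inducing to $k$ and pulling back to $F$, we obtain an $\cE$-module $B_i$ of rank $\deg x_i\cdot\dim A$.

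We now apply the tensor functor $Q$, which preserves ranks.
The idempotent $P$ is central in $\End(M^\vee\otimes M)$, hence $\cG$-equivariant by Lemma \ref{idempotent}.
So $Q\cE$ is the $\cG$-stable subalgebra $\End(A)\subset\End(V\otimes A)$.
Put $\widetilde\cG=\cG\times_{\mathrm{PGL}(A)}\GL(A)$.
This group acts on
\[
V=\Hom_{\End(A)}(A,QM)\qquad\text{and}\qquad D_i=\Hom_{\End(A)}(A,QB_i),
\]
and its central $\Gm$ acts with weight $-1$ on each of them.
We have $\dim D_i=\deg x_i$.
Choose integers with $n_1\deg x_1+n_2\deg x_2=1$.
Then $\Gm$ acts trivially on
\[
V'=V\otimes(\det D_1)^{-n_1}\otimes(\det D_2)^{-n_2},
\]
so $V'$ is a representation of $\cG$.
The Galois actions on $V'$ and $V$ agree projectively, so they differ by a character.
This character occurs in $V'\otimes V^\vee$ and is therefore Weil.
We remove it from $sV'$ using Lemma \ref{honda}.
\end{proof}

\subsection{Motivic parameters}\label{parameters}
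\begin{defi}
Let $\hG$ be a reductive group, not necessarily connected.
A \emph{parameter} is a homomorphism $\sigma\colon\Gamma_F\to\hG(\Lambda)$ such that $V\circ\sigma$ is a semisimple Weil representation for every $V\in\Rep(\hG)$.
An \emph{extension} of $\sigma$ is a homomorphism $\phi\colon\cG\to\hG$ with $\phi\circ r=\sigma$.
\end{defi}

A parameter with an extension $\phi$ is motivic, by means of the tensor functor $V\mapsto s(V\circ\phi)$.
In what follows, $H$ is the monodromy group of $\sigma$.

\begin{theo}\label{general}
There is a reductive group $H\cdot T\supset H$, where $T$ is a normal torus commuting with $H^\circ$, such that $\sigma$ has an extension $\cG\to H\cdot T$.
\end{theo}

\begin{proof}
Let $F'$ be the fixed field of $\sigma^{-1}(H^\circ)$.
Choose irreducible representations $V_j$ of $H^\circ$, finite in number, whose sum is faithful.
By Proposition \ref{irreducible}, they are realizations of motives $M_j$ over $F'$.
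The motive $M=\bigoplus_j\Ind M_j$ realizes to the faithful representation
\[
\bigoplus_j\Ind_{H^\circ}^HV_j=\bigoplus_j\ \bigoplus_{h\in H/H^\circ}hV_j
\]
of $H$.
Let $T$ be the group of automorphisms which are scalar on each summand $hV_j$.
It is a torus, normalized by $H$ and centralized by $H^\circ$.

The motive $M$ is a module over the Artin algebra $R$ attached to $\bigsqcup_j\Spec F'$.
The primitive idempotents of $\rho_\ell(R)$ cut out the $hV_j$.
Averaging the isomorphism $M\simeq sQM$ with the separability idempotent of $R$ makes it $R$-linear.
This does not change its image under $Q$, so it remains an isomorphism.
With this choice, the action of $R$ is $\cG$-equivariant, and $\cG^1$ preserves each $hV_j$.

Let $\sG$ be the image of $\cG$ in $\GL(\rho_\ell M)$, so that $\sW=H$.
The group $\sN^\circ$ acts irreducibly on each $hV_j$.
By Schur's lemma $\sC\subset T$, and Theorem \ref{structure} gives $\sG\subset H\cdot T$.
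\end{proof}

\begin{coro}\label{rankone}
Suppose that, over finite extensions of $k$, every rank one motive with trivial realization is trivial.
Then $\sigma$ has an extension $\cG\to H$.
\end{coro}

\begin{proof}
In the preceding proof, $\cG_{F'}$ maps into $H^\circ T$.
A character of the torus $H^\circ T/H^\circ$ gives a character $\theta$ of $\cG_{F'}$ which is trivial on $\Gamma_{F'}$.
It is a summand of the restriction of some $V\in\Rep(\cG)$.
By Lemma \ref{idempotent}, it defines a rank one summand of $(sV)_{F'}$ with trivial realization.
This summand is constant by Proposition \ref{fixed}, hence trivial by hypothesis.
Reducing an isomorphism with the unit object modulo the nilpotent ideal of Lemma \ref{idempotent}, applied to $1\oplus sV$, shows that $\theta=1$.
So $\cG_{F'}$ maps into $H^\circ$, and $\cG=r(\Gamma_F)\cdot\cG_{F'}$ maps into $H$.
\end{proof}

\begin{theo}\label{central}
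Suppose that $Z(H^\circ)$ lies in a torus $S\subset\hG$ centralizing $H$.
Then $\sigma$ has an extension $\cG\to H\cdot S\subset\hG$.
\end{theo}

\begin{proof}
Fix a basis of $X^*(S)$, and let $\chi$ be one of its elements.
Its restriction to $Z(H^\circ)$ is invariant under $\pi_0(H)$.
The based root datum of $H^\circ$ gives an exact sequence of $\pi_0(H)$-modules
\[
0\to\mathbf Z\Phi\to X^*\to X^*(Z(H^\circ))\to0 .
\]
The simple roots are permuted, so $\rH^1(\pi_0(H),\mathbf Z\Phi)=0$.
Hence $\chi|_{Z(H^\circ)}$ lifts to an invariant weight $\lambda$.
Adding a multiple of the sum of the positive roots makes $\lambda$ dominant.

Let $V_\lambda$ be the corresponding irreducible representation of $H^\circ$.
The obstruction to extending it to $H$ lies in $\rH^2(\pi_0(H),\Lambda^\times)$.
By Tate's theorem, $\rH^2(\Gamma_F,\Lambda^\times)=0$ for the discrete trivial module $\Lambda^\times$ \cite[\S6, Thm.~4]{Ser77}.
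So there is a representation $V_\chi$ of $\Gamma_F$ which agrees with $V_\lambda\circ\sigma$ on an open subgroup.
It is strongly irreducible and Weil.
By Proposition \ref{irreducible}, it extends to a representation of $\cG$.

Choose an algebraic quotient $\sG$ with $\sW\cap\sG^1=\sW^\circ$, through which all the $V_\chi$ and the extension of Theorem \ref{general} factor.
Then $\sigma$ factors through a surjection $\sW\to H$, which we also denote by $\sigma$.
The group $\sigma(\sN^\circ)$ contains the derived group of $H^\circ$, so
\begin{equation}\label{center}
\sigma(\sW\cap\sC)=\sigma(\sW^\circ\cap\sC)\subset Z(H^\circ).
\end{equation}
By Schur's lemma, $\sC$ acts on $V_\chi$ by a character $\theta_\chi$.
This character is invariant under conjugation by $\sG$.
The $\theta_\chi$ define a homomorphism $\theta\colon\sC\to S$ with $\chi\circ\theta=\theta_\chi$.

On $\sW^\circ$ we have $V_\chi=V_\lambda\circ\sigma$.
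Together with \eqref{center}, this shows that $\theta=\sigma$ on $\sW\cap\sC$.
Since $S$ centralizes $H$, the map $(w,c)\mapsto\sigma(w)\theta(c)$ is a homomorphism on $\sW\ltimes\sC$.
It is trivial on the kernel of the surjection $\sW\ltimes\sC\to\sG$ of Theorem \ref{structure}, and so gives the desired extension.
\end{proof}

The second assertion of Theorem D i) follows by taking for $S$ the central torus $\widehat T\subset\hG_+$.

\begin{coro}\label{adjoint}
There is a tensor functor $\Rep^{\mathrm{ad}}(\Gamma_F)\to\Mot(F)$ whose composition with $\rho_\ell$ is the inclusion.
The functor $\rho_\ell$ is fully faithful on its image.
\end{coro}

\begin{proof}
An object $V$ is semisimple, and its constituents have determinants of finite order, so it is Weil.
Apply Theorem \ref{central} with $S=1$.
For every large enough $\sG$, the Galois action on $V$ extends to $\sG$ with $\sC$ acting trivially.
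This extension is unique, because $\sG=\sW\sC$.
It is compatible with passage to a larger quotient, whose subgroup $\sC$ maps into the given one.
By uniqueness it is compatible with tensor products, and every Galois equivariant map is $\sG$-equivariant.
We compose with $s$.
The last assertion follows because $\rho_\ell$ is faithful.
\end{proof}

\subsection{From cusp forms to motives}\label{cusp}
Let $G$ be a split semisimple group over $k$, and let $N\subset X$ be a finite subscheme.
By \cite[Thm.~0.1]{Laf18}, there is a decomposition
\[
\mathcal C_c^{\mathrm{cusp}}\big(\mathrm{Bun}_{G,N}(k),\Lambda\big)=\bigoplus_\sigma\mathfrak H_\sigma ,
\]
indexed by conjugacy classes of continuous semisimple homomorphisms $\sigma\colon\Gamma_F\to\hG(\Lambda)$ unramified outside $N$.
For $x\notin N$ and $V\in\Rep(\hG)$, the Hecke operator $T_{V,x}$ acts on $\mathfrak H_\sigma$ by $\tr(\sigma(\Fr_x)\mid V)$.
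Theorem D applies to every $\sigma$ whose Frobenius eigenvalues are Weil numbers.
For $N=\emptyset$, this covers all $\sigma$ that occur, by the theorem of Gaitsgory, V.~Lafforgue and Raskin \cite[Cor.~2.6.11(b)]{GLRa}.
We spell out the Zariski dense case, at any level.

\begin{coro}
Suppose that $\mathfrak H_\sigma\ne0$ and that $\sigma$ has Zariski dense image.
\begin{enumerate}
\item There is a tensor functor $M_\sigma\colon\Rep(\hG_+)\to\Mot(F)$ such that, for all $x\notin N$ and $V\in\Rep(\hG_+)$, the operator $T_{V|_{\hG},x}$ acts on $\mathfrak H_\sigma$ by the trace of $\Fr_x$ on $\rho_\ell(M_\sigma(V))$.
\item If $G$ is simply connected, the same holds with $\hG$ in place of $\hG_+$. In this case $\sigma$ has a unique extension $\cG\to\hG$, this extension is surjective, and every Galois invariant class of every $M_\sigma(V)$ is motivated.
\end{enumerate}
\end{coro}

\begin{proof}
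By Theorem \ref{lafforgue} i), $\sigma$ is a parameter.
Part i) is Theorem \ref{central}.
In ii) the group $\hG$ is adjoint, so Corollary \ref{adjoint} applies.
Any extension maps $\sN^\circ$ onto $\hG$.
It therefore maps $\sC$ into $Z(\hG)=1$, and is determined by $\sigma$ by Theorem \ref{structure}.
\end{proof}

\end{document}
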